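\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rk}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\x}{\times}
\newcommand{\step}[1]{\medskip\noindent\underline{\smash{\textsl{#1:}}}\ \,}

\begin{document}

\title[Branched covering $4$-manifolds in low degree]{Branched covering $4$-manifolds by products and by symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

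\begin{abstract}
We show that every closed simply-connected smooth $4$-manifold has a $4$-fold branched cover of the form $T^2\x\Sigma_g$. This degree is optimal, and we determine the genera that occur. With no hypothesis on the fundamental group, every closed oriented smooth $4$-manifold is $4$-fold branched covered by a surface bundle over a surface, and $3$-fold branched covered by a symplectic $4$-manifold. The main tool is that every $\pi_1$-surjective map of degree at least $4$ between closed oriented smooth $4$-manifolds is homotopic to a branched covering.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with two questions:

\smallskip
\noindent\textit{How many sheets are needed to cover a simply-connected $4$--manifold by some $T^2\x\Sigma_g$? Is there still a symplectic branched cover when the fundamental group is arbitrary?}

\smallskip
\noindent Both come from the work of Auckly, Baykur, Casals, Kolay, Lidman and Zuddas \cite{ABCKLZ}. They proved that $16$ sheets suffice, remarked that a less explicit construction gives $8$, and left the second question open. More recently, Bais, Piergallini and Zuddas \cite{BPZ} proved a theorem which gives $4$ sheets when the target has a handle decomposition without $1$-- and $3$--handles. Whether every simply-connected $4$--manifold has such a decomposition is a well-known open problem. Our first result needs no such hypothesis, and is sharp in both the degree and the genus.

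\begin{theorem}\label{thm1}
Let $X$ be a closed oriented simply-connected smooth $4$--manifold.
\begin{enumerate}
\item[(a)] For $d\geq4$ and $g\geq0$, there is a degree $d$ branched covering $T^2\x\Sigma_g\to X$ if and only if
\[2g+1\geq\max\{b_2^+(X),b_2^-(X)\}\]
and either $d$ is even or $X$ is spin. In particular, degree $4$ is always attained.
\item[(b)] If $X$ is neither spin nor homotopy equivalent to $\CP\cs\CPb$, then there is no branched covering $T^2\x\Sigma_g\to X$ of degree less than $4$, for any $g$.
\end{enumerate}
\end{theorem}

\noindent Passing to the universal cover gives degree $4\,|\pi_1(X)|$ when $\pi_1(X)$ is finite. For general fundamental groups one has to give up products \cite{KotschickLoh}. Surface bundles turn out to be enough, and the second question has a positive answer with a universal degree.

\begin{theorem}\label{thm2}
Let $X$ be any closed connected oriented smooth $4$--manifold.
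\begin{enumerate}
\item[(a)] For every $d\geq4$ there is a degree $d$ branched covering $X'\to X$, where $X'$ is a $\Sigma_g$--bundle over $\Sigma_h$ with $g,h\geq2$.
\item[(b)] There is a degree $3$ branched covering $X'\to X$, where $X'$ is a closed connected symplectic $4$--manifold.
\end{enumerate}
\end{theorem}

\noindent The bundles in (a) are symplectic too \cite{Thurston}. By (b), a non-orientable closed $4$--manifold has a symplectic branched cover of degree $6$. The closest earlier result for arbitrary $X$ is that of Fine and Panov \cite{FinePanov}, who found a map of positive degree from a symplectic manifold to $X$; it is not asserted to be a branched covering, and its degree is not controlled. We do not know whether $3$ can be lowered to $2$ in (b). Remark~\ref{double} shows that it cannot if the deck transformation is to preserve the symplectic form up to sign.

Both theorems rest on a criterion for deforming a map to a branched covering, which also describes the branch loci above.

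\begin{theorem}\label{thm3}
Let $f\colon M\to N$ be a map of degree $d$ between closed connected oriented smooth $4$--manifolds.
\begin{enumerate}
\item[(a)] If $d\geq4$ and $f$ is surjective on $\pi_1$, then $f$ is homotopic to a branched covering. The branch locus is an embedded surface if $d\geq5$, and an immersed surface with transverse double points if $d=4$.
\item[(b)] If $d=3$, and $f$ is bijective on $\pi_1$ and surjective on $\pi_2$, then for some $r$ the composition $M\cs_r\CPb\to M\to N$ is homotopic to a branched covering. The branch locus is a surface, smoothly embedded except at one point, where it is the cone on a link.
\end{enumerate}
\end{theorem}

Part (a) is the $4$--dimensional analogue of a theorem of Edmonds \cite{Edmonds3} on maps of degree at least $3$ between $3$--manifolds. For $N$ without $1$-- and $3$--handles it is due to \cite{BPZ}. The bound $d\geq4$ is needed, as $T^4$ is not a $3$--fold branched cover of $S^4$ \cite{BE78}. See Remark~\ref{elliptic} for the relation with \cite{PankkaSouto}. The closest precedent for (b) is the theorem of Blair, Cahn, Kjuchukova and Meier \cite{BCKM} that a $4$--manifold without $1$--handles is a $3$--fold cover of $S^4$ with one singular branch point.

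In the spirit of Edmonds' work, we make the preimages of the handles of $N$ as connected as possible, and then apply known extension theorems for coverings of balls, one handle at a time. To deduce Theorem~\ref{thm2} we also need suitable maps to deform. These exist even in degree one.

\begin{proposition}\label{prop}
Let $X$ be a closed connected oriented smooth $4$--manifold and let $d\geq1$. There are maps of degree $d$
\begin{enumerate}
\item[(a)] $E\to X$, surjective on $\pi_1$, where $E$ is a $\Sigma_g$--bundle over $\Sigma_h$ with $g,h\geq2$;
\item[(b)] $M\to X$, bijective on $\pi_1$ and surjective on $\pi_2$, where $M$ is a closed connected symplectic $4$--manifold.
\end{enumerate}
\end{proposition}

\section{Proof of Theorem \ref{thm3}}

Manifolds are compact, oriented and smooth, and coverings preserve orientations. Branch surfaces may be non-orientable. We write $\Sigma_g^b$ for a connected surface of genus $g$ with $b$ boundary circles. A blow-up is a connected sum with $\CPb$. Recall that blowing up a transverse double point of a surface separates the two branches, whatever the sign of the point.

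\subsection{Preliminaries}
As in \cite{ABCKLZ}, a branched covering is a smooth, proper, open, finite-to-one surjection which is a local diffeomorphism wherever it is locally injective.

\begin{definition}
A \emph{simple covering} is a branched covering, with possibly disconnected total space, whose branch locus is a properly embedded submanifold of codimension $2$, and whose monodromy sends every meridian to a transposition.
\end{definition}

We pass freely between the smooth and PL categories. Our final coverings are simple away from finitely many double points or cone points of the branch surface. They are made smooth by smoothing the branch surface and lifting the smooth structure of the base, using the model $(z,w)\mapsto(z^2,w)$, and realizing the cone on a branched covering $b\colon S^3\to S^3$ of degree $3$ by $x\mapsto e^{1-1/|x|}\,b(x/|x|)$. Since smoothings of a PL $4$--manifold are unique up to isotopy, this affects neither the total space nor the homotopy class.

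We use three known extension theorems.

\begin{enumerate}
\item[(E1)] \emph{Let $F$ be a connected manifold of dimension $k=2$ or $3$, with $\partial F$ connected if $k=3$. Every simple covering $\partial F\to S^{k-1}$ of degree $d\geq3$ extends to a simple covering $F\to D^k$.}

For $k=2$ the boundary covering is unbranched and this is classical. For $k=3$ it is due to Berstein and Edmonds \cite[Section 6]{BE}.

\smallskip
\item[(E2)] \emph{Let $W$ be a connected $4$--manifold with connected boundary, and let $b\colon\partial W\to S^3$ be a simple covering of degree $d\geq4$ which bounds some simple covering of $D^4$. Then $b$ extends to a branched covering $W\to D^4$, whose branch surface is embedded if $d\geq5$ and has only transverse double points if $d=4$.}

This is the theorem of Piergallini and Zuddas \cite[Theorem 1.4]{PZ1}, in the form stated in \cite[Theorem 4.2]{BPZ}.

\smallskip
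\item[(E3)] \emph{Let $Y$ be a closed connected $3$--manifold, and let $C$ be $Y\x[0,1]$ with a $1$--handle or a $2$--handle attached to $Y\x1$. Every simple $3$--fold covering $b\colon Y\x0\to S^3\x0$ extends to a simple covering $C\to S^3\x[0,1]$.}

See \cite[Section 6]{BE} for $1$--handles and \cite{EdmondsH} for $2$--handles.
\end{enumerate}

Let us recall why the extension in (E3) can be taken simple. A $1$--handle corresponds to the birth of a small unknot in the branch link. For a $2$--handle, put the link in bridge position, so that the bridge sphere lifts to a Heegaard surface of $Y$. Adding bridges stabilizes this surface, so by the Reidemeister--Singer theorem we may assume that it contains the attaching circle as a non-separating curve. Every mapping class of the surface is a lift \cite{Hilden}. Hence the curve is isotopic to the closed component of the preimage of an arc joining two branch points. A band along this arc produces the $2$--handle, and half twists in the band adjust the framing \cite{Montesinos}.

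Our first lemma will provide the hypothesis of (E2).

\begin{lemma}\label{bound}
Let $V$ be a connected $4$--manifold with $\partial V=S^3$, and let $b$ be a connected simple covering of $S^3$ which bounds a simple covering of $V$. Then $b$ bounds a simple covering of $D^4$.
\end{lemma}

\begin{proof}
The monodromy group of $b$ is transitive and generated by transpositions, so it is the full symmetric group. Represent generators of $\pi_1(V)$ by disjoint circles missing the branch surface. After multiplying them by loops coming from $\partial V$, we may assume that they have trivial monodromy. Surgery on these circles and on their lifts makes $V$ simply-connected without changing $b$. Likewise, we may take connected sums at points off the branch surface, covering the new summands trivially. By Wall's theorem \cite{Wall}, we may therefore assume that $V=D^4\cs_m\CP\cs_n\CPb$.

Let $S$ be one of the $m+n$ disjoint spheres of square $\pm1$, made transverse to the branch surface. Over a thin tubular neighborhood $U$ of $S$, the covering is pulled back from a simple covering of $S$. By the L\"uroth--Clebsch normal form, applied to each component, the latter has a Hurwitz system of the form $(t_1,t_1,t_2,t_2,\dots)$. So it extends to a simple covering of $S\x[0,1]$, branched over trivial arcs, which is trivial over $S\x1$. Pull this back to $\partial U\x[0,1]$ by the Hopf map $\partial U\to S$, and cap off with a trivially covered $4$--ball. In this way $U$ can be replaced by a ball. Doing so for every $S$ turns $V$ into $D^4$.
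\end{proof}

In the next two lemmas, $g\colon W\to V$ is a map of non-zero degree between connected $4$--manifolds, with $g^{-1}(\partial V)=\partial W$.

\begin{lemma}\label{onto}
If some $3$--ball $\Delta\subset\partial V$ has connected preimage, then $g$ is surjective on $\pi_1$.
\end{lemma}

\begin{proof}
Lift $g$ to the covering space of $V$ corresponding to $g_*\pi_1(W)$. The image of the lift meets only one of the sheets over $\Delta$. If there were several sheets, the lift would not be surjective, and $g$ would have degree zero.
\end{proof}

Fix $k\in\{1,2,3\}$, and let $h_i=D^k\x D^{4-k}\subset V$ be disjoint handles meeting $\partial V$ in $\partial D^k\x D^{4-k}$. We call $g$ \emph{adapted} if $g^{-1}(h_i)=F_i\x D^{4-k}$ for properly embedded $k$--manifolds $F_i\subset W$, and $g=g_i\x\id$ there. In that case we write $V'$ and $W'$ for the closures of the complements of the handles and of their preimages. The following is the usual ambient surgery on a transverse preimage.

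\begin{lemma}\label{tube}
Let $g$ be adapted and let $v\in\partial D^{4-k}$. Let $\beta\subset W'$ be a properly embedded arc with ends in $\Int F_i\x\{v\}$, such that $g|_\beta$ is homotopic in $V'$, rel ends, to a path in $D^k\x\{v\}$. Then $g$ is homotopic rel $\partial W$ to an adapted map for which $F_i$ is tubed to itself along $\beta$, and the other $F_j$ are unchanged.
\end{lemma}

\begin{proof}
Take $v=(-1,0,\dots,0)$, and prolong $\beta$ radially until its ends reach $F_i\x0$. After a homotopy which does not change the preimages of the cores, $g$ sends the interior of $\beta$ into $\Int D^k\x(0,1)v$. Near $\beta$, let $g''$ be the $D^{4-k}$--component of $g$. Choose coordinates $(t,x,y)\in\R\x\R^k\x\R^{3-k}$ around $\beta=[-1,1]\x0\x0$ such that
\[g''(t,x,y)=\varepsilon\,(t^2-1,\,y)\]
near both ends, with $\varepsilon>0$ small. Orientations are no obstacle, since $x$ may be reflected at one end. Both sides of this formula send the interior of $\beta$ to the open ray through $v$. So a linear interpolation, which creates no zeros, makes it hold near all of $\beta$.

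Now add to the first component of $g''$ a standard bump function, supported close to $\beta$ and equal to $2\varepsilon$ on $\beta$. This is a homotopy of $g$. It replaces two $k$--disks in the zero set by a tube $S^{k-1}\x[-1,1]$. Finally, expanding thin neighborhoods of the cores onto the handles makes the map adapted again.
\end{proof}

\subsection{The argument}
Until Step 4 we assume only that $d\geq3$ and that $f$ is surjective on $\pi_1$. Choose a handle decomposition of $N$ with one $0$--handle and one $4$--handle. Let $N_k$ be the union of the handles of index at most $k$, and put
\[V_k=N\setminus\Int N_k,\qquad W_k=f^{-1}(V_k).\]
For $k=0,1,2,3$ in turn, we deform $f$ so that:
\begin{itemize}
\item[$(*_k)$] $f$ is a simple $d$--fold covering over $N_k$; $W_k$ is a connected submanifold with boundary $f^{-1}(\partial V_k)$; and there is a ball $\Delta=D^2\x[0,1]\subset\partial V_k$ over which $f$ is $p\x\id$.
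\end{itemize}
Here $p\colon D^2\to D^2$ is the simple $d$--fold covering with $d-1$ branch points. Since $\partial V_k$ and $f^{-1}(\Delta)$ are connected, $(*_k)$ implies that $\partial W_k$ is connected.

\step{Step 1} \emph{The $0$--handle.} We may assume that the center $y$ of $N_0$ is a regular value. As $f$ is surjective on $\pi_1$, the points of $f^{-1}(y)$ are the vertices of an embedded tree whose edges map to null-homotopic loops. By general position, a homotopy which does not change $f^{-1}(y)$ moves the image of a ball neighborhood $B$ of this tree into $N_0$. The map $\partial B\to N_0\setminus\{y\}\simeq S^3$ has degree $d$. We can therefore deform $f$ inside $B$ so that it maps a smaller ball $B'$ onto $N_0=D^2\x D^2$ by $p\x\id$, and misses $y$ outside $B'$. Pushing $f(M\setminus B')$ radially out of $N_0$ gives $(*_0)$.

\step{Step 2} \emph{The $1$-- and $2$--handles.} Let $k=1$ or $2$, assume $(*_{k-1})$, and let $g\colon W_{k-1}\to V_{k-1}$ be the restriction of $f$. We may take the $k$--handles to be thin and attached away from $\Delta$ and from the branch link. By transversality we make $g$ adapted, rel boundary. The $F_i$ have codimension at least $2$, so $W'=W_k$ is connected. By Lemma~\ref{onto}, $\pi_1(W_k)\to\pi_1(V_k)$ is onto. Hence any two components of $F_i$ can be joined by an arc satisfying the hypothesis of Lemma~\ref{tube}: take any arc and correct it by a loop.

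If $k=1$, we use this to absorb all circles of $F_i$ into its arcs. There remain $d$ arcs. Since $g$ preserves orientation on the boundary, each of them has one end over each point of $\partial D^1$. Thus $g_i$ is homotopic rel boundary to a trivial covering.

If $k=2$, we make each $F_i$ connected. By (E1), $g_i|_{\partial F_i}$ extends to a simple covering $F_i\to D^2$. This is homotopic to $g_i$ rel boundary, because $D^2$ is contractible.

In both cases we perform these homotopies on $F_i\x D^{4-k}$, extend them over $W_k$ with values in $V_k$, and use a collar to push the image of $\Int W_k$ off $\partial V_k$. This gives $(*_k)$.

\step{Step 3} \emph{The $3$--handles.} After an ambient isotopy of the connected $3$--manifold $\partial V_2$, each attaching sphere contains a slice $D^2\x\{t\}$ of $\Delta$, all of them are transverse to the branch link, and all miss a smaller cylinder $D^2\x[t',t'']$, which becomes the new $\Delta$. Make $g\colon W_2\to V_2$ adapted. Each $\partial F_i$ is connected, since it is a branched cover of a sphere in which some disk has connected preimage. It remains to remove the closed components of the $F_i$, and for this we use Stallings' folding argument \cite{Stallings}.

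Choose $g$, among the adapted maps in its homotopy class rel boundary, so that $\bigcup F_i$ has as few components as possible. Let $\Gamma$ be the connected graph with a vertex for each component of $W_3$ and an oriented edge for each component of $\bigcup F_i$. The corresponding graph for $V_2$ is a rose $\Gamma_0$, with one petal for each $3$--handle, and $g$ induces a graph map $\Gamma\to\Gamma_0$. The collapse $V_2\to\Gamma_0$ is a homotopy equivalence, so $\Gamma\to\Gamma_0$ is surjective on $\pi_1$ by Lemma~\ref{onto}.

Suppose that two distinct edges over the same petal have the same initial vertex, or the same terminal vertex. Then an arc in $W_3$ joins the corresponding components of $F_i\x\{v\}$. As $V_3$ is a ball, Lemma~\ref{tube} applies and lowers the number of components, a contradiction. So $\Gamma\to\Gamma_0$ is an immersion, and sends reduced loops to reduced loops. By surjectivity, each petal lifts to a loop at the base vertex. This uses up all possible edges at that vertex, so $\Gamma=\Gamma_0$.

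Thus $W_3$ and all the $F_i$ are connected. We apply (E1) to each $F_i$ and obtain $(*_3)$ as in Step 2.

\step{Step 4} \emph{The $4$--handle.} Let $d\geq4$. The connected simple covering $\partial W_3\to\partial V_3=S^3$ bounds a simple covering of $N_3$, and so by Lemma~\ref{bound} it bounds one of $D^4$. By (E2) it extends to a branched covering $W_3\to V_3$ with the required branch surface. As $V_3$ is a ball, this extension is homotopic to $f|_{W_3}$ rel boundary. This proves (a).

\subsection{Three sheets}
Now let $f$ be as in (b), and identify $\pi_1(M)$ with $\pi=\pi_1(N)$. We refine Steps 2 and 3 so that $W_3$ becomes simply-connected, and then use (E3) in place of (E2). After each blow-up we compose $f$ with the blow-down map and keep the same notation.

\step{Step 2$'$} \emph{We can arrange that $\pi_1(W_2)\to\pi_1(V_2)$ is bijective.} Assume $(*_1)$. Then $W_1$ and $V_1$ are complements of $1$--handlebodies, and both have fundamental group $\pi$. The map $\pi_2(W_1)\to\pi_2(M)$ is onto. The kernel of $\pi_2(V_1)\to\pi_2(N)$ is generated over $\Z\pi$ by the belt spheres of the $1$--handles, and these lift to $W_1$. Hence $\pi_2(W_1)\to\pi_2(V_1)$ is onto.

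Make the surfaces $F_i$ connected as in Step 2. Then $G=\pi_1(W_2)$ maps onto the free group $\Phi=\pi_1(V_2)$. Put
\[K=\ker(G\to\Phi),\qquad R'=\ker(G\to\pi),\qquad R=\ker(\Phi\to\pi),\]
so that $R=R'/K$. Denoting by tildes the covering spaces with group $\pi$, we have exact rows
\[
\begin{CD}
H_2(\widetilde W_1)@>>>H_2(\widetilde W_1,\widetilde W_2)@>>>H_1(R')@>>>0\\
@VVV @VVV @VVV\\
H_2(\widetilde V_1)@>>>H_2(\widetilde V_1,\widetilde V_2)@>>>H_1(R)@>>>0.
\end{CD}
\]
The left vertical arrow is onto, by the previous paragraph. Each $F_i$ is connected and $\pi_1(F_i)\to\pi$ is trivial, so both middle terms are free $\Z\pi$--modules with one normal disk for each $i$ as a basis. The middle arrow is thus bijective, and hence so is the right one. As $R$ is free, the exact sequence
\[0=H_2(R)\to K/[R',K]\to H_1(R')\to H_1(R)\]
gives $K=[R',K]$.

The group $R'$ is normally generated in $G$ by meridians $\mu_i$ of the $F_i$. So $K$ is normally generated by the commutators $[\mu_i,x]$ with $x\in K$. Finitely many of them suffice, since $G$ is finitely generated and $G/K$ is finitely presented. For each of these, take an arc which leaves $F_i\x\{v\}$ along the path basing $\mu_i$, follows $x$, and returns parallel to that path. As $x\in K$, Lemma~\ref{tube} applies to this arc. By van Kampen's theorem, the tube changes the group of the complement precisely by identifying the meridians at its two ends, that is, by the relation $[\mu_i,x]=1$.

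After adding these tubes, $\pi_1(W_2)$ is isomorphic to $\Phi$. It still maps onto $\Phi$ by Lemma~\ref{onto}, and so maps isomorphically because $\Phi$ is Hopfian. The $F_i$ are still connected, and we finish Step 2 as before.

\step{Step 3$'$} \emph{After blow-ups, we can arrange that $W_3$ is simply-connected.} Make $W_3$ and the $3$--manifolds $F_i$ connected as in Step 3, and regard $W_3$ as $W_2$ cut along $F=\bigcup F_i$. Choose disjoint circles $\gamma_j\subset\Int W_3$ which normally generate $\pi_1(W_3)$. They map into the ball $V_3$, so by Step 2$'$ they bound generically immersed disks in $\Int W_2$, transverse to $F$. After blowing up the double points, these disks are embedded and disjoint. Call their union $D$.

Suppose that $D$ meets $F$, and let $\delta\subset D$ be the disk bounded by an innermost circle of $D\cap F$. Blow up an interior point of $\delta$ and replace $D$ by its proper transform. Then do ambient surgery on $F$ along $\delta$, replacing $\partial\delta\x D^2$ by $\delta\x\partial D^2$. The $F_i$ stay connected, disjoint and cooriented, their boundaries are unchanged, and $D\cap F$ loses one circle.

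The effect on $W_3$ is to remove $\delta\x D^2$ and to attach it again, as a $2$--handle, on the other side of $F$. The removal does not change the fundamental group, because the meridian of $\delta$ bounds the punctured exceptional sphere. So the new $W_3$ is connected, and its fundamental group is still normally generated by the $\gamma_j$.

The new $F$ comes from an adapted map: extend the boundary map first to maps $F_i\to D^3$, and then to $W_3\to V_3$, using that the targets are balls. The homomorphism $\pi_1(W_2)\to\pi_1(V_2)$ is read off by intersecting loops with $F$, and loops can be chosen to miss $\delta\x D^2$, so it has not changed. As $V_2$ is aspherical and $\partial W_2$ is connected, the new map is homotopic to the old one rel boundary.

After finitely many repetitions, $D\subset W_3$ and therefore $\pi_1(W_3)=1$. We finish Step 3 as before.

\step{Step 4$'$} \emph{After further blow-ups, $W_3$ is built on its boundary from $1$--handles, $2$--handles and one $4$--handle.} Start with a handle decomposition of $W_3$ on $\partial W_3$ having no $0$--handles and one $4$--handle. Write $W_3=A\cup A'$, where $A$ consists of a collar and the $1$-- and $2$--handles, and $A'\cong\natural_s(S^1\x D^3)$. Let $J\subset\partial A'$ be the standard link of $s$ circles $S^1\x\{\mathrm{pt}\}$. As $\pi_1(A)=\pi_1(W_3)=1$, this link bounds immersed disks in $A$. Blowing up their double points only adds $2$--handles to $A$, so we may assume that the disks are disjoint and embedded.

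Consider a Morse function on $A$, increasing from $\partial W_3$ to $\partial A'$, which gives its handle decomposition and is generic on the disks. Drag each interior local maximum of the disks upwards, along an arc missing the disks, and out through $\partial A'$. This leaves a properly embedded surface $D_0\subset A$ without interior maxima. Its boundary is $J\sqcup U$, where $U$ is an unlink split from $J$. A critical point of index $j$ on a surface contributes a $(j+1)$--handle to its exterior \cite[Section 6.2]{GS}. So the exterior $A_0$ of $D_0$ is built on $\partial W_3$ from $1$-- and $2$--handles.

Attach $(-1)$--framed $2$--handles to $A$ along $U$. This blows up $A$ and does not change the pair $(\partial A',J)$, so gluing $A'$ back gives a blow-up of $W_3$. The cores of the new handles close up $D_0$ to disjoint disks bounded by $J$, whose exterior is again $A_0$. Neighborhoods of these disks are $2$--handles which cancel the $1$--handles of $A'$. So the blown-up $W_3$ is the union of $A_0$ and a $4$--ball, as claimed.

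Finally, all the levels of $A_0$ are connected, so by (E3) the simple covering $\partial W_3\to S^3$ extends to a simple covering $A_0\to S^3\x[0,1]$. Coning the resulting covering $S^3\to S^3$ gives a branched covering $W_3\to V_3$. It is homotopic to $f|_{W_3}$ rel boundary, and this proves (b). \qed

\section{Proof of Theorem \ref{thm1}}

Put $M=T^2\x\Sigma_g$ and $n=\max\{b_2^+(X),b_2^-(X)\}$. The intersection form of $M$ is $(2g+1)H$, where $H$ is the hyperbolic plane with standard basis $e_1,e_2$. Let $Q(d)$ denote the intersection form $Q$ of $X$ multiplied by $d$.

\step{Part (a)} By Duan and Wang \cite[Theorem 3]{DuanWang}, a closed oriented $4$--manifold has a degree $d$ map to the simply-connected manifold $X$ if and only if $Q(d)$ embeds isometrically in its intersection form. By Theorem~\ref{thm3}(a), it therefore suffices to decide when $Q(d)$ embeds in $(2g+1)H$; compare \cite[Section 3]{BPZ}.

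An embedding forces $n\leq2g+1$. It also forces $Q(d)$ to be even, so that $d$ is even or $X$ is spin. For the converse we use the classification of indefinite unimodular forms. If $Q$ is even, adding copies of $\pm E_8$ embeds it in $nH$, and $e_1,de_2$ span a copy of $H(d)$ in $H$. If $Q$ is odd, adding copies of $\langle\pm1\rangle$ embeds it in $n(\langle1\rangle\oplus\langle-1\rangle)$, and for even $d$ the vectors $e_1\pm\frac d2e_2$ span a copy of $\langle d\rangle\oplus\langle-d\rangle$ in $H$.

\step{Part (b)} As $X$ is not spin, the degree must be even. Suppose that it is $2$. Then $X=M/\tau$ for an orientation-preserving topological involution $\tau$, and $H^*(X;\Q)$ is the invariant part of $H^*(M;\Q)$. Thus $\tau^*=-1$ on $H^1(M;\Q)$, and $\tau^*$ fixes every product of two $1$--dimensional classes.

If $g=0$, then $\tau^*$ is an isometry of $H$ fixing $e_1$, and so it is the identity. This gives $b_2^\pm(X)=1$, and $X\simeq\CP\cs\CPb$, which was excluded.

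If $g\geq1$, the ring $H^*(M;\Q)$ is generated in degree one, so the Lefschetz number of $\tau$ is $\sum b_i(M)>0$. By Smith theory \cite{Borel}, the fixed set consists of points and closed surfaces, and its Euler characteristic is this Lefschetz number. There are no isolated fixed points, since the quotient is a manifold. So some component is $S^2$ or $\RP$. Lift $\tau$ to an involution of the universal cover $\R^4$ fixing a point over this component. The fixed set of the lift has a closed surface as a component. This is impossible, because the fixed set of an involution of $\R^4$ is acyclic mod $2$. \qed

\section{Proof of Theorem \ref{thm2}}

Blow-ups of symplectic manifolds are symplectic, so the two parts of Theorem~\ref{thm2} follow from the corresponding parts of Theorem~\ref{thm3} and Proposition~\ref{prop}. We now prove the proposition. We first dominate $X$ by an achiral Lefschetz fibration. We then trade its singular fibers for commutators, as in \cite{EKKOS}, inside regions on which the map is constant.

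\step{Step 1} By Etnyre and Fuller \cite{EtnyreFuller}, or by Baykur \cite[Theorem 5.1]{Baykur}, $X$ is the union of two achiral Lefschetz fibrations over $D^2$ which induce the same open book on their common boundary. Let $P$ be its page. Removing a neighborhood of the binding, we get
\[X=Z\cup(\partial P\x D^3),\]
where $Z\to S^2$ is an achiral Lefschetz fibration with fiber $P$, which restricts to the projection on $\partial Z=\partial P\x S^2$. In particular, $\pi_1(X)$ is the quotient of $\pi_1(P)$ by the vanishing cycles.

Let $P'=\overline P\cs\Sigma_3$, let $T\cong\Sigma_3^1$ be the added piece of $P'$, and put $Z_1=Z\cup(P'\x S^2)$. This is an achiral Lefschetz fibration with closed fiber $\Sigma=P\cup P'$. Define $u_1\colon Z_1\to X$ as follows. On $Z$ it is the inclusion. It maps a collar $\partial P\x[0,1]\x S^2$ in $P'\x S^2$ radially onto $\partial P\x D^3$. On the rest, it projects to the surface factor, collapses $T$ to a point, and maps the result onto one fixed page. A generic point of $Z$ has a single preimage, so $\deg u_1=1$.

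On the fiber $\Sigma$ containing that page, $u_1$ collapses $T$ and folds the double of $P$ onto $P$. Hence $\pi_1(\Sigma)\to\pi_1(X)$ is onto. Its kernel is normally generated by $\pi_1(T)$ and by simple closed curves $c_1,\dots,c_n\subset\Sigma\setminus T$, namely the vanishing cycles and the doubles of arcs cutting $P$ into a disk. Adding a trivial curve if necessary, we assume that $n\geq1$. Choose $z\in P'$ away from $T$, the collar and these curves.

Pull $Z_1$ back by a cyclic $d$--fold covering $S^2\to S^2$ branched at two other regular values. We obtain an achiral Lefschetz fibration $Z_d\to S^2$ and a degree $d$ map $u\colon Z_d\to X$, which is constant on $T\x S^2$ and on the section $\{z\}\x S^2$. We keep one lift of $\Sigma$ as the reference fiber.

\step{Step 2} Choose disjoint small disks in the base, away from the reference value. Take one around each critical value, and associate to it its vanishing cycle $c$. Take $n$ more next to the reference value, and associate to them the curves $c=c_1,\dots,c_n$.

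For each such disk $D$, let $S\cong\Sigma_3^2$ be a regular neighborhood, in the fiber minus $z$, of the union of $T$, $c$ and an arc joining them. The part of $Z_d$ over $D$ splits as
\[S_D\cup\big((\Sigma\setminus\Int S)\x D\big),\]
where the \emph{block} $S_D$ fibers over $D$ with regular fiber $S$. The block is either $S\x D$, or $S\x D$ with a $2$--handle along $c$, and that handle cancels a $1$--handle. In both cases $S_D$ is a $1$--handlebody, and $u$ kills its fundamental group. After a homotopy, we may therefore assume that $u$ is constant on each block and on a product neighborhood $\nu(z)\x S^2$ of the section.

Let $C$ be the complement in $Z_d$ of the interiors of these disjoint pieces. Form $C'$ from $C$ by making, for each $D$, the replacement
\[\big(\Sigma\setminus\Int(S\cup\nu(z))\big)\x D\quad\rightsquigarrow\quad\big(\Sigma\setminus\Int(S\cup\nu(z))\big)\x\Sigma_m^1,\]
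with $m\geq2$ to be chosen. The pinch map $\Sigma_m^1\to D$ induces a degree one map $\kappa\colon(C',\partial C')\to(C,\partial C)$. Now cap off each component of $\partial C'$ with any $4$--manifold bounding it, and extend $u\kappa$ by a constant over each cap. The resulting map to $X$ has degree $d$. Indeed, both this map and $u$ factor through the space obtained from $C$ by collapsing each boundary component, and the two fundamental classes have the same image there.

\step{Step 3} The mapping class group of $S$ rel boundary is perfect, because $S$ has genus $3$ \cite[Theorem 5.1]{Korkmaz}. So, given any product $w$ of right-handed Dehn twists on $S$, the monodromy of $S_D$ around $\partial D$ equals $w$ times a product of $m$ commutators, for all large $m$. This factorization defines a Lefschetz fibration over $\Sigma_m^1$ with fiber $S$ and trivialized horizontal boundary. It agrees with $S_D$ over the boundary circle, and its vanishing cycles are those of $w$.

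Use these fibrations as caps in place of the blocks, and fill in the remaining boundary component with $\nu(z)\x\Sigma_h$, where $\Sigma_h$ is the new base. We obtain a Lefschetz fibration $E\to\Sigma_h$ with only positive critical points, a section $\sigma$ of square zero, and a degree $d$ map $E\to X$ which is constant near $\sigma$. This map is surjective on $\pi_1$, already on the reference fiber. If every $w$ is empty, then $E$ is a surface bundle. This proves (a).

\step{Step 4} For (b), choose each $w$ to consist of twists about non-separating curves which normally generate $\pi_1(S)$. Then $\pi_1(T)$ and all the $c_j$ are trivial in $\pi_1(E)$. By \cite[Theorem 10.2.18]{GS}, $E$ has a symplectic form for which $\sigma$ is symplectic. The rational surface $\CP\cs_{4h+5}\CPb$ has a genus $h$ Lefschetz fibration over $S^2$ with a section, so the complement of a regular fiber is simply-connected. Let $M$ be the symplectic sum \cite{Gompf} of $E$ and this surface, suitably scaled, along $\sigma$ and that fiber. This only changes one cap, so we still have a degree $d$ map $f\colon M\to X$.

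By van Kampen's theorem, $\pi_1(M)$ is the quotient of $\pi_1(E)$ by the normal closure of $\pi_1(\sigma)$. It is thus a quotient of $\pi_1(\Sigma)$ in which the kernel of $\pi_1(\Sigma)\to\pi_1(X)$ dies. So $f$ is bijective on $\pi_1$.

It remains to check $\pi_2$, which for $M$ and $X$ is $H_2(\,\cdot\,;\Lambda)$ with $\Lambda=\Z[\pi_1(X)]$. In the base of $Z$, choose a disk $D_*$ containing the two branch values and no critical value. The union of $\partial P\x D^3$ and the part of $Z$ over $D_*$ is a copy of $P\x D^2$, hence a $1$--handlebody. By general position, any $2$--sphere in $X$ can be homotoped off it. The sphere then lifts to $Z_d$, away from the section, and it can be pushed off the blocks for the same reason. So $H_2(C;\Lambda)\to H_2(X;\Lambda)$ is onto. Since $\kappa$ has degree one, Poincar\'e--Lefschetz duality shows that $H_2(C';\Lambda)\to H_2(C;\Lambda)$ is onto as well. As $C'\subset M$, the map $f$ is surjective on $\pi_2$. \qed

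\section{Ancillary Remarks}

We close with some examples, an application, and the cases that remain open.

\begin{rk}[Genus of the cover]
For Dolgachev surfaces and for knot surgered $\mathrm{K}3$ surfaces, the degree $16$ coverings described in \cite{ABCKLZ} have $g=22$ and $g=88$. Theorem~\ref{thm1} gives degree $4$ with $g=4$ and $g=9$, and no smaller genus is possible in any degree. On the other hand, our coverings are not explicit towers of double coverings, so the compatibility with spin structures discussed in \cite{ABCKLZ} has no counterpart here. We have also not determined which spin manifolds are covered by some $T^2\x\Sigma_g$ in degree $3$.
\end{rk}

\begin{rk}[Coverings by the $4$--torus]\label{elliptic}
By Theorem~\ref{thm1}, every closed simply-connected smooth $X$ with $b_2^\pm(X)\leq3$ is $4$--fold branched covered by $T^4$. Taking the covering to be PL and composing with $\R^4\to T^4$ shows that $X$ is quasiregularly elliptic. The condition $b_2^\pm(X)\leq3$ is necessary for this, by Heikkil\"a and Pankka \cite{HP}. So it characterizes quasiregular ellipticity of such $X$ for every smooth structure, exotic ones included.

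For the standard smooth structures, such coverings were found in \cite[Theorem 1.2]{PZ2}. The earlier paper \cite{PankkaSouto} asserts that $T^4$ does not branch cover $\cs_3(S^2\x S^2)$, and infers that Edmonds' theorem fails in dimension $4$. That assertion is already contradicted by \cite{PZ2}, and it is likewise incompatible with Theorem~\ref{thm3}.
\end{rk}

\begin{rk}[Double coverings]\label{double}
Let $Y$ be an aspherical homology $3$--sphere and $X=(S^1\x Y)\cs(S^1\x S^3)$. Then $X$ has no double branched cover $(M,\omega)$ whose deck involution $\tau$ is smooth and satisfies $\tau^*\omega=\pm\omega$.

Suppose that it does. Since $b_2(X)=0$,
\begin{enumerate}
\item[(i)] $\tau_*=-1$ on $H_2(M;\R)$.
\end{enumerate}
So $\tau$ is anti-symplectic, and its fixed surface $L$ is Lagrangian. From (i) and the $G$--signature theorem, $\sigma(M)=-L\cdot L=\chi(L)$. As $\chi(M)=2\chi(X)-\chi(L)$, we also have:
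\begin{enumerate}
\item[(ii)] $\chi(M)+\sigma(M)=-4$;
\item[(iii)] $M$ has a map of non-zero degree to $S^1\x Y$.
\end{enumerate}
Among all closed symplectic $4$--manifolds with an anti-symplectic involution satisfying (i)--(iii), choose one minimizing first the number of components of $L$, and then $b_2(M)$.

This $M$ is minimal. Indeed, for a generic tame $J$ with $\tau^*J=-J$, all simple $J$--spheres have $c_1\geq1$ \cite{Welschinger}, so any exceptional class is represented by an embedded $J$--sphere. This sphere is $\tau$--invariant by (i) and positivity of intersections, and it meets $L$ because its square is odd. Blowing it down equivariantly would preserve (i)--(iii) and the number of components of $L$.

By (iii), $M$ is neither rational nor ruled, so $2\chi(M)+3\sigma(M)\geq0$ \cite{Taubes,Liu}. With (ii), this gives $\chi(L)=\sigma(M)>0$. A sphere component of $L$ would have square $-2$, against (i), so some component is $\RP$. An equivariant symplectic cut replaces its neighborhood by that of a $(-4)$--sphere, on which $\tau$ acts antipodally. This preserves (i) and (ii). It preserves (iii) too, since every map from $\RP$ to $S^1\x Y$ is null-homotopic. But $L$ has lost a component, a contradiction.

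Without a condition on $\tau$, it remains open whether every closed oriented $4$--manifold has a symplectic double branched cover.
\end{rk}

\end{document}
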